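\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Fit}{\mathrm{Fit}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title{Agnostic learning on the Boolean hypercube via blockwise projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

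\begin{document}
\maketitle

\begin{abstract}
We show that if the functions in a class simplify under random restrictions, then the class can be learned agnostically under the uniform measure, using non-adaptive membership queries. This allows us to
\begin{enumerate}
\item Answer a question of Gopalan, Kalai and Klivans \cite{GKK08b}: DNF formulas of polynomial size can be learned agnostically in polynomial time. This is the main algorithmic consequence of the Fourier entropy--influence conjecture and of Mansour's conjecture. The best unconditional running time was $n^{O(\log\log n)}$. The excess error may be any fixed power of $1/\log n$.
\item Remove the corresponding $\log\log$ factor for circuits of every constant depth, and learn in polynomial time some classes whose spectrum is not concentrated on polynomially many Fourier coefficients.
\item Learn De Morgan formulas of size $s$ in time $\poly(n)\exp(s^{1/3+o(1)})$, and branching programs of size $s$ in time $\poly(n)\exp(s^{1/2+o(1)})$.
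\end{enumerate}
The two conjectures themselves remain open. Our hypotheses are not sparse polynomials: they store a table of values on a product set and extend it to the cube one block of coordinates at a time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

For $f:\pmo^n\to\pmo$, let $\Inf_i(f)$ be the probability that flipping the $i$-th bit of a uniform input changes the value of $f$. The total influence $I(f)=\sum_i\Inf_i(f)$ is the normalized edge boundary of $f$. A recurring theme in the analysis of Boolean functions is that a small boundary forces structure. It forces an influential coordinate, by the theorem of Kahn, Kalai and Linial \cite{KKL88}, and closeness to a junta, by the theorem of Friedgut \cite{Fri98}. Eldan and Gross \cite{EG22}, proving a conjecture of Talagrand \cite{Tal97}, obtained a common strengthening of the KKL inequality and of Talagrand's surface-area inequality.

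These theorems concern individual coordinates, and they do not yield a short description of $f$. When $I(f)$ is of order $\log n$, as it is for the Tribes function, Friedgut's junta may contain all the coordinates. A short description would follow from the \emph{Fourier entropy--influence conjecture} of Friedgut and Kalai \cite{FK96},
\begin{equation}\label{eq:fei}
\sum_{S\subseteq[n]}\hat f(S)^2\log\frac{1}{\hat f(S)^2}\le C\cdot I(f),
\end{equation}
which would place all but $\eps$ of the Fourier weight on $2^{O(I(f)/\eps)}$ coefficients. A DNF formula with $s$ terms has $I(f)=O(\log s)$ \cite{Bop97}, so for constant $\eps$ it would be concentrated on $\poly(s)$ coefficients. This is the constant-error case of \emph{Mansour's conjecture} \cite{Man94}.

Much of the interest in both conjectures comes from learning theory. Write $\dist(f,g)=\Prob[f(x)\ne g(x)]$ for uniform $x$, and $\dist(f,\cF)=\min_{c\in\cF}\dist(f,c)$. An algorithm \emph{learns the class $\cF$ agnostically} \cite{KSS94} if, given $\eps$ and query access to an \emph{arbitrary} function $f:\pmo^n\to\pmo$, it outputs a circuit $h$ which with probability at least $2/3$ satisfies
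\[
\dist(h,f)\le\dist(f,\cF)+\eps .
\]
Jackson \cite{Jac97} learned DNF formulas in polynomial time under the promise that $f$ is itself a DNF. Gopalan, Kalai and Klivans \cite{GKK08a} showed that every class concentrated on polynomially many Fourier coefficients can be learned agnostically in polynomial time, and they asked the following \cite{GKK08b}.

\begin{question}\label{q:gkk}
Can DNF formulas of polynomial size be learned agnostically in polynomial time, for every constant $\eps>0$?
\end{question}

Either conjecture would give a positive answer. Unconditionally, Mansour's bound \cite{Man95} gives time $n^{O(\log\log n)}$. Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS20} extended this to all functions with $I(f)=O(\log n)$, but did not lower the exponent. Polynomial time is known for random DNFs and for DNFs in which each variable is read few times \cite{KLW10,LT21}. See \cite{PS26} for recent work on the two conjectures.

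\subsection{Our results}

We answer Question \ref{q:gkk} without bounding the number of large Fourier coefficients. Throughout, $n\ge2$, $0<\eps\le1/2$, and logarithms are in base $2$.

\begin{thm}\label{thm:dnf}
For every $A\ge1$, DNF formulas with $s$ terms can be learned agnostically in time
\[
(ns)^{O_A(1)}\cdot\exp\big(O_A(\eps^{-1/A})\big).
\]
In particular, the time is polynomial in $n$ and $s$ whenever $\eps\ge(\log ns)^{-A}$. The queries are non-adaptive.
\end{thm}

This is a consequence of a general principle. A \emph{$p$-random restriction} $\rho$ leaves each coordinate free with probability $p$ and otherwise fixes it to a uniform value, independently over the coordinates. Let $\cC_R$ be the set of functions computed by circuits with at most $R$ gates of fan-in two, and put
\[
\Delta_{m,R}(c)=\E\,\dist(c_\rho,\cC_R),\qquad\rho\text{ a $(1/m)$-random restriction}.
\]

\begin{thm}\label{thm:general}
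Let $m,R\ge1$ be integers and let $\Lambda=mR\log n/\eps$. The class
\[
\Big\{c:\pmo^n\to\pmo\ \Big|\ \Delta_{m,R}(c)\le 2^{-10}\eps^2/m\Big\}
\]
can be learned agnostically with $\Lambda^{O(m)}$ non-adaptive queries, in time $\poly(n)\cdot\Lambda^{O(m+R)}$.
\end{thm}

We apply Theorem \ref{thm:general} in two directions.

\subparagraph*{Circuits of bounded depth}

Here circuits have AND and OR gates of unbounded fan-in and negations at the inputs, and the size is the number of gates. Decision lists, which include DNFs and CNFs, are defined in Section \ref{sec:prelim}.

\begin{thm}\label{thm:depth}
Fix $D\ge2$, $A\ge1$ and $0<\gamma<1$, and let $L=\log(ns)+\eps^{-1/A}$. Let $\cF$ be the class of depth-$D$ circuits of size $s$, together with the decision lists of size $s$. The following can be learned agnostically, with non-adaptive queries, in time $2^{O_{D,A,\gamma}(L^{D-1})}$:
\begin{enumerate}
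\item the class $\cF$;
\item the class of all functions $\Phi(c_1,\ldots,c_q)$ with $c_1,\ldots,c_q\in\cF$, where $\Phi$ is a fan-in two circuit with at most $L^{1-\gamma}$ gates.
\end{enumerate}
\end{thm}

Theorem \ref{thm:dnf} is the case $D=2$ of the first part. For polynomial size and constant $\eps$, the time in the first part is $2^{O(\log^{D-1}n)}$. Tal's Fourier bounds \cite{Tal17} give $2^{O(\log^{D-1}n\cdot\log\log n)}$.

The second part goes beyond what Fourier concentration can give. Consider the parity of $q=\lfloor\sqrt{\log n}\rfloor$ balanced Tribes functions on disjoint sets of about $n/q$ variables. The empty Fourier coefficient of Tribes is $o(1)$, and every other one is bounded by an influence, hence by $n^{-1+o(1)}$. All but $o(1)$ of the weight of the parity therefore lies on coefficients of size $n^{-\Omega(q)}$, and any polynomial number of coefficients carries weight $o(1)$. Nevertheless, Theorem \ref{thm:depth} learns such functions in polynomial time.

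\subparagraph*{Formulas and branching programs}

The size of a formula is its number of leaves, and the size of a branching program is its number of nodes.

\begin{thm}\label{thm:formulas}
Let $\eps\ge1/s$. De Morgan formulas of size $s$ can be learned agnostically in time $\poly(n)\exp(s^{1/3+o(1)})$. Branching programs of size $s$, and formulas of size $s$ over the full binary basis, can be learned agnostically in time $\poly(n)\exp(s^{1/2+o(1)})$.
\end{thm}

These bounds beat the trivial $2^n$ up to sizes $n^{3-o(1)}$ and $n^{2-o(1)}$, which are the thresholds of the classical lower bounds for these models \cite{Has98,Nec66}. For De Morgan formulas, Reichardt's approximate degree bound \cite{Rei11} and polynomial regression \cite{KKMS08} give time $n^{O(\sqrt s)}$ for constant $\eps$. We know of no earlier algorithm with a smaller power of $s$ in the exponent.

\subparagraph*{What remains open}

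We do not prove \eqref{eq:fei} or Mansour's conjecture. Our algorithm is not polynomial in $1/\eps$. It also does not cover every function of total influence $O(\log n)$, because Theorem \ref{thm:general} needs restrictions to be simple up to an error much smaller than $1/m$, which a bound on $I(c)$ does not provide.

\subsection{Proof outline}

Split the coordinates at random into $m$ blocks. A \emph{row} of a function is its restriction to one block, with all other coordinates fixed. If $c$ is a DNF of polynomial size and $m$ is a large multiple of $\log n/\log\log n$, then a typical row of $c$ is very close to a DNF with at most $(\log n)^{1/2}$ literals (Lemma \ref{lem:shrink}). Such a row can be learned from $N=\mathrm{polylog}(n)$ of its values. The points at which these values are read can be chosen in advance, with one set $P_b$ serving all the rows of block $b$.

Now store the values of a function on the product set $P_1\times\cdots\times P_m$, which has $N^m=\poly(n)$ points. To predict the value at $x$, first learn each stored row of block $1$ and evaluate it at the first block of $x$. This produces a table of predictions indexed by $P_2\times\cdots\times P_m$. Treat block $2$ of this table in the same way, and continue until a single number is left. Different rows may depend on different variables, and we never look for a set of Fourier characters that is good for all of them.

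The danger is that every step is fed the errors of the previous ones. If each step multiplied the error by a constant, nothing would survive $m$ steps. We avoid this by making the row learner an approximate \emph{orthogonal projection} onto the convex hull of the small circuits. Whatever its input, it then moves no farther from any small circuit, up to a small additive error (Proposition \ref{prop:row}). The errors of the $m$ steps therefore add (Proposition \ref{prop:sweep}). We obtain a random map $\Pi$ which replaces an arbitrary bounded function by one with a short description, and which barely increases its distance to $c$. This is all that projected gradient descent requires of a projection, and Theorem \ref{thm:general} follows.

Several ingredients are borrowed. Gradient descent with an approximate projection is the framework of \cite{GKK08a}, whose projection is onto sparse polynomials, and we use the analysis of Zinkevich \cite{Zin03}. Treating blocks of coordinates one at a time is familiar from derandomization \cite{AW89,LV96}. The closest analogue of Theorem \ref{thm:general} is the construction of pseudorandom generators from shrinkage by Impagliazzo, Meka and Zuckerman \cite{IMZ19}, whose seed lengths are the exponents in Theorem \ref{thm:formulas}. Hypotheses built from stored tables also appear in \cite{CIKK16}. The compression of narrow decision lists is due to Lovett, Wu and Zhang \cite{LWZ21}, and finding influential variables from correlated pairs is in the spirit of \cite{BMOS05}. To our knowledge, the composition of non-expansive row learners on a product set is new.

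\section{Preliminaries}\label{sec:prelim}

We write $C$ for positive constants, not necessarily the same at each occurrence. They are universal unless stated otherwise.

\subsection{Boolean functions}

We follow the notation of \cite{OD14}. For real functions on $\pmo^B$, let $\ip uv=\E[uv]$ and $\norm u^2=\ip uu$ under the uniform measure, and write $u=\sum_{S\subseteq B}\hat u(S)\chi_S$. For $J\subseteq B$, the function $u^{\subseteq J}=\sum_{S\subseteq J}\hat u(S)\chi_S$ is the average of $u$ over the coordinates outside $J$.

For $0<\lambda<1$, the \emph{noisy influence} of coordinate $j$ is
\[
\Inf_j^{\lambda}(u)=\sum_{S\ni j}\lambda^{|S|-1}\hat u(S)^2 .
\]
Since $k\lambda^{k-1}\le1/(1-\lambda)$ for every $k$,
\begin{equation}\label{eq:suminf}
\sum_j\Inf_j^{\lambda}(u)\le\frac{\norm u^2}{1-\lambda}.
\end{equation}
A \emph{$\lambda$-correlated pair} $(y,\tilde y)$ consists of a uniform point $y$ and the point $\tilde y_j=\sigma_jy_j$, where the $\sigma_j$ are independent signs of mean $\lambda$, independent of $y$. One such pair carries information on all the noisy influences at once.

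\begin{lem}\label{lem:pair}
For a $\lambda$-correlated pair and every $j$,
\[
\E\Big[u(y)u(\tilde y)\,\frac{y_j\tilde y_j-\lambda}{1-\lambda^2}\Big]=\Inf_j^{\lambda}(u).
\]
\end{lem}

\begin{proof}
We have $y_j\tilde y_j=\sigma_j$ and $\E[u(y)u(\tilde y)\mid\sigma]=\sum_S\hat u(S)^2\chi_S(\sigma)$. The expectation $\E[\chi_S(\sigma)(\sigma_j-\lambda)]$ is $0$ if $j\notin S$, and is $\lambda^{|S|-1}(1-\lambda^2)$ if $j\in S$.
\end{proof}

We also use Hoeffding's inequality: the average of $N$ independent variables in $[-K,K]$ deviates from its mean by more than $a$ with probability at most $2\exp(-Na^2/2K^2)$.

\subsection{Circuits and random restrictions}

For a set $J$ of coordinates, $\cC_R(J)$ denotes the functions computed by at most $R$ gates, each an arbitrary Boolean function of two inputs, where an input is a variable in $J$, a constant or an earlier gate. Every $g\in\cC_R(J)$ depends on at most $2R$ variables, and
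\begin{equation}\label{eq:count}
|\cC_R(J)|\le\big(16(|J|+R+2)^2\big)^R .
\end{equation}
Fixing variables does not increase the number of gates, so
\begin{equation}\label{eq:closed}
g\in\cC_R(B),\ J\subseteq B\quad\Longrightarrow\quad g^{\subseteq J}\in\mathrm{conv}\,\cC_R(J).
\end{equation}

A \emph{term} is a conjunction of literals on distinct variables. A \emph{decision list} is a sequence of rules $(T_i,b_i)$, each a term and a value in $\pmo$, together with a default value. It outputs $b_i$ for the first satisfied term $T_i$, and the default if there is none. Its \emph{size} is the number of rules, and its \emph{width} is the largest number of literals in a term. A DNF or CNF is a decision list of the same size and width. A list of size $t$ and width $k$ belongs to $\cC_{t(k+1)+1}$.

A $p$-random restriction followed by a $p'$-random restriction is a $pp'$-random restriction. We need three facts about restrictions. The first is H\aa stad's switching lemma.

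\begin{lem}[\cite{Has86}; see {\cite[Section 4.4]{OD14}}]\label{lem:switch}
If $g$ is a DNF or CNF of width $w$ and $\rho$ is a $p$-random restriction with $p\le1/5$, then $g_\rho$ has decision tree depth at least $k$ with probability at most $(5pw)^k$.
\end{lem}

The second is the compression theorem of Lovett, Wu and Zhang. What matters for us is that the exponent of $\delta$ can be made arbitrarily small.

\begin{lem}[\cite{LWZ21}]\label{lem:compress}
Let $0<\beta\le1/3$ and $0<\delta<1$. Every decision list of width $k$ is within distance $\delta$ of a decision list of width at most $k$ and size at most $(2/\beta)^{2k}\delta^{-3\beta}$.
\end{lem}

The third is due to Tal.

\begin{lem}[\cite{Tal14}]\label{lem:degree}
There is a constant $C_0\ge1$ such that for every De Morgan formula $g$ of size at most $\ell$ and every $j\ge1$, a $p$-random restriction satisfies $\Prob[\deg g_\rho\ge j]\le(C_0p\sqrt\ell)^j$.
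\end{lem}

The appendix derives the last two lemmas in exactly these forms.

\section{The main tool: A blockwise projection}

Throughout this section, fix $R\ge1$ and a power of two $\delta\le1/2$. Let $r$ be the power of two in $[2R,4R)$, and set
\begin{equation}\label{eq:params}
\lambda=1-\frac1r,\qquad\tau=\frac{\delta^2}{5r},\qquad N=\Big\lceil Cr^4\delta^{-4}\log\frac n\delta\Big\rceil ,
\end{equation}
where $C$ is a sufficiently large constant.

\subsection{One block}

Let $B\subseteq[n]$. A \emph{design} on $B$ is a random list $P$ of $3N$ points of $\pmo^B$. It consists of $N$ pairs $(y^i,\tilde y^i)$, each $\lambda$-correlated, and $N$ uniform points $z^i$, the pairs and the points being independent. Write
\[
\ip uv_P=\frac1N\sum_{i=1}^Nu(z^i)v(z^i),\qquad\norm u_P^2=\ip uu_P .
\]
Given the values on $P$ of a function $u:\pmo^B\to[-1,1]$, define the function $\Fit_P(u):\pmo^B\to[-1,1]$ as follows.
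\begin{enumerate}
\item For each $j\in B$, compute
\[
\hat I_j=\frac1N\sum_{i=1}^Nu(y^i)u(\tilde y^i)\,\frac{y^i_j\tilde y^i_j-\lambda}{1-\lambda^2},
\]
and let $J=\{j:\hat I_j\ge\tau\}$. If $|J|>2r/\tau$, reset $J$ to $\emptyset$.
\item Start from $v\equiv1$. As long as some $g\in\cC_R(J)$ satisfies $\ip{u-v}{g-v}_P>\delta$, take the first such $g$ in a fixed enumeration and replace $v$ by $v+\frac\delta4(g-v)$. The final $v$ is $\Fit_P(u)$.
\end{enumerate}
The second step is the Frank--Wolfe iteration \cite{FW56} for projecting $u$ onto $\mathrm{conv}\,\cC_R(J)$.

\begin{lem}\label{lem:time}
The loop stops after at most $16/\delta^2$ updates. The values of $\Fit_P(u)$ are dyadic rationals with $\poly(1/\delta)$ bits. If the same holds for the values of $u$, then $\Fit_P(u)$ can be computed and evaluated at a given point in time $\poly(n,N)\cdot(r/\delta)^{O(R)}$.
\end{lem}

\begin{proof}
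Since $\norm{g-v}_P^2\le4$, an update decreases $\norm{u-v}_P^2$ by at least $\frac\delta2\cdot\delta-\frac{\delta^2}{16}\cdot4=\frac{\delta^2}4$, and initially $\norm{u-v}_P^2\le4$. Each update adds $\log(4/\delta)$ bits to the values of $v$, regardless of the precision of $u$. Finally, $|J|\le10r^2/\delta^2$, so by \eqref{eq:count} there are $(r/\delta)^{O(R)}$ circuits to search.
\end{proof}

The next proposition assumes no relation between $u$ and $c$. It is essential that the coefficient of $\norm{u-c}^2$ is exactly $1$.

\begin{prop}\label{prop:row}
For every $u:\pmo^B\to[-1,1]$ and every $c:\pmo^B\to\pmo$,
\[
\E_P\norm{\Fit_P(u)-c}^2\le\norm{u-c}^2+20\delta+8\,\dist(c,\cC_R(B)).
\]
\end{prop}

\begin{proof}
Write $v=\Fit_P(u)$. We first define two good events.

Let $E_1$ be the event that $|\hat I_j-\Inf_j^\lambda(u)|\le\tau/2$ for all $j\in B$. The summands of $\hat I_j$ are bounded by $(1+\lambda)/(1-\lambda^2)=r$. By Lemma \ref{lem:pair} and Hoeffding's inequality,
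\[
\Prob[E_1^c]\le2n\exp(-N\tau^2/8r^2)\le\delta .
\]
On $E_1$, every $j$ with $\hat I_j\ge\tau$ has noisy influence at least $\tau/2$. By \eqref{eq:suminf} there are at most $2r/\tau$ such coordinates, so $J$ is not reset. Hence
\begin{equation}\label{eq:outside}
\Inf_j^\lambda(u)\le3\tau/2\qquad\text{for all }j\in B\setminus J .
\end{equation}

Let $E_2$ be the event that for all $g,g'\in\cC_R(J)$,
\[
|\ip ug_P-\ip ug|\le\delta\qquad\text{and}\qquad|\ip g{g'}_P-\ip g{g'}|\le\delta .
\]
The points $z^i$ are independent of $J$, and $\log|\cC_R(J)|\le CR\log(r/\delta)$. Hoeffding's inequality and a union bound give $\Prob[E_2^c]\le\delta$.

Assume that $E_1$ and $E_2$ hold. When the loop stops, $\ip{u-v}{g-v}_P\le\delta$ for all $g\in\cC_R(J)$, and hence for all $g$ in the convex hull. The inequalities of $E_2$ also extend to the convex hull, which contains $v$. Expanding $\ip{u-v}{g-v}$ into four inner products, we obtain
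\begin{equation}\label{eq:variational}
\ip{u-v}{g-v}\le5\delta\qquad\text{for all }g\in\mathrm{conv}\,\cC_R(J).
\end{equation}

Now let $g\in\cC_R(B)$ be closest to $c$, and let $V$ be the set of variables on which $g$ depends, so that $|V|\le r$. Every $S\subseteq V$ has $\lambda^{|S|-1}\ge(1-1/r)^{r-1}\ge1/e$. By Cauchy--Schwarz and \eqref{eq:outside},
\[
\ip u{g-g^{\subseteq J}}^2\le\sum_{S\subseteq V,\ S\not\subseteq J}\hat u(S)^2\le e\sum_{j\in V\setminus J}\Inf_j^\lambda(u)\le\frac{3er\tau}2\le\delta^2 .
\]
The function $v$ depends only on $J$, so it is orthogonal to $g-g^{\subseteq J}$. Using \eqref{eq:closed} and \eqref{eq:variational},
\[
\ip{u-v}{g-v}=\ip{u-v}{g^{\subseteq J}-v}+\ip u{g-g^{\subseteq J}}\le6\delta .
\]
Therefore, on $E_1\cap E_2$,
\[
\norm{v-g}^2=\norm{u-g}^2-\norm{u-v}^2+2\ip{u-v}{g-v}\le\norm{u-g}^2+12\delta .
\]
The complement of $E_1\cap E_2$ has probability at most $2\delta$, and always $\norm{v-g}^2\le4$. Thus $\E\norm{v-g}^2\le\norm{u-g}^2+20\delta$.

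Finally, $|(a-1)^2-(a+1)^2|\le4$ for $a\in[-1,1]$. Replacing $g$ by $c$ therefore changes each of $\norm{v-g}^2$ and $\norm{u-g}^2$ by at most $4\,\dist(c,g)$.
\end{proof}

\subsection{All the blocks}

Assign each coordinate independently and uniformly to one of the blocks $B_1,\ldots,B_m$. Given the blocks, draw independent designs $P_1,\ldots,P_m$ on them. Empty blocks are allowed. For a function $u$ on $\pmo^n$ and a point $x$, the \emph{row} of $u$ through $x$ in block $b$ is
\[
u_{x,b}(y)=u\big(y,x_{[n]\setminus B_b}\big),\qquad y\in\pmo^{B_b}.
\]
For $u:\pmo^n\to[-1,1]$, define
\[
(\Pi_bu)(x)=\Fit_{P_b}(u_{x,b})(x_{B_b}),\qquad\Pi u=\Pi_m\cdots\Pi_2\Pi_1u .
\]
Thus $\Pi_b$ replaces every row of block $b$ by its fit, using the same design for all rows. Each $\Pi_b$ is a nonlinear map from $[-1,1]$-valued functions to $[-1,1]$-valued functions. Let
\[
G=P_1\times\cdots\times P_m\subseteq\pmo^n .
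\]

\begin{lem}\label{lem:local}
The function $\Pi u$ is determined by the blocks, the designs and the values of $u$ on $G$, a set of at most $(3N)^m$ points. Given these data, with values of $\poly(1/\delta)$ bits, $\Pi u$ can be evaluated at any point in time $(3N)^m\,\poly(n,N)\,(r/\delta)^{O(R)}$.
\end{lem}

\begin{proof}
Put $u_b=\Pi_b\cdots\Pi_1u$ and $u_0=u$. Fix $x$, and for $0\le b\le m$ consider the table
\[
\mathcal T_b=\Big(u_b(x_{B_1},\ldots,x_{B_b},p_{b+1},\ldots,p_m)\ :\ p_{b+1}\in P_{b+1},\ldots,p_m\in P_m\Big).
\]
The table $\mathcal T_0$ lists the values of $u$ on $G$, and $\mathcal T_m$ is the single number $(\Pi u)(x)$. By the definition of $\Pi_b$, the entry of $\mathcal T_b$ indexed by $(p_{b+1},\ldots,p_m)$ is obtained by one call to $\Fit_{P_b}$. The input to this call is the list of $3N$ entries of $\mathcal T_{b-1}$ indexed by $(p_b,p_{b+1},\ldots,p_m)$ with $p_b\in P_b$. There are at most $(3N)^m$ calls in total, and Lemma \ref{lem:time} applies to each.
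\end{proof}

\begin{prop}\label{prop:sweep}
For every $u:\pmo^n\to[-1,1]$ and every $c:\pmo^n\to\pmo$,
\[
\E\norm{\Pi u-c}^2\le\norm{u-c}^2+m\big(20\delta+8\Delta_{m,R}(c)\big),
\]
where the expectation is over the blocks and the designs.
\end{prop}

\begin{proof}
Keep the notation $u_b$. Condition on the blocks and on $P_1,\ldots,P_{b-1}$. Then $u_{b-1}$ is a fixed function on the whole cube, and $P_b$ is still a design on $B_b$. Apply Proposition \ref{prop:row} to the rows $(u_{b-1})_{x,b}$ and $c_{x,b}$, and average over a uniform $x$. This gives
\[
\E_{P_b}\norm{u_b-c}^2\le\norm{u_{b-1}-c}^2+20\delta+8\,\E_x\,\dist\big(c_{x,b},\cC_R(B_b)\big).
\]
Each coordinate lies in $B_b$ independently with probability $1/m$. So $c_{x,b}$ is a $(1/m)$-random restriction of $c$, and after removing the conditioning, the last term becomes $8\Delta_{m,R}(c)$. Sum over $b=1,\ldots,m$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}

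Let $\eta$ be the power of two in $(\eps/8,\eps/4]$, let $\delta$ be the largest power of two not exceeding $\eta^2/40m$, and let $T=\eta^{-2}$. With the parameters \eqref{eq:params}, both $N$ and $r/\delta$ are at most $\Lambda^{O(1)}$.

Let $f$ be the unknown function, and let $c$ be a function in the class that is closest to $f$. The algorithm does not use $c$. Since $\Delta_{m,R}(c)\le2^{-10}\eps^2/m\le\eta^2/16m$, Proposition \ref{prop:sweep} gives
\begin{equation}\label{eq:fejer}
\E\norm{\Pi u-c}^2\le\norm{u-c}^2+\eta^2\qquad\text{for every }u:\pmo^n\to[-1,1].
\end{equation}

\subsection*{The iteration}

Let $\mathrm{clip}(a)$ be the point of $[-1,1]$ nearest to $a$. Set $h_0=0$ and
\[
h_{i+1}=\Pi^{(i)}\big(\mathrm{clip}(h_i+\eta f)\big),\qquad 0\le i<T,
\]
where the $\Pi^{(i)}$ are independent copies of $\Pi$, each with its own blocks, designs and product set $G^{(i)}$.

We represent $h_{i+1}$ by the blocks and designs of $\Pi^{(i)}$ and the table of values of $\mathrm{clip}(h_i+\eta f)$ on $G^{(i)}$. To fill in the table, we query $f$ on $G^{(i)}$ and evaluate $h_i$ there from its own representation, using Lemma \ref{lem:local}. Once this is done, $h_{i+1}$ can be evaluated without reference to $f$ or $h_i$, so representations do not grow with $i$. The whole iteration uses $T(3N)^m=\Lambda^{O(m)}$ queries and time $\poly(n)\Lambda^{O(m+R)}$.

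Clipping does not increase the distance to $c$, and $\Pi^{(i)}$ is independent of $h_i$. By \eqref{eq:fejer} and $\norm f=1$,
\[
\E\norm{h_{i+1}-c}^2\le\E\norm{h_i+\eta f-c}^2+\eta^2=\E\norm{h_i-c}^2+2\eta\,\E\ip f{h_i-c}+2\eta^2 .
\]
Sum over $0\le i<T$, using $\norm{h_0-c}^2=1$ and $T\eta^2=1$. We get $0\le3+2\eta\sum_{i<T}\E\ip f{h_i-c}$, that is,
\begin{equation}\label{eq:regret}
\frac1T\sum_{i=0}^{T-1}\E\ip f{h_i}\ge\ip fc-\frac32\eta .
\end{equation}

\subsection*{Rounding}

Choose $i$ uniformly from $\{0,\ldots,T-1\}$ and $\theta$ uniformly from $[-1,1]$, and let $H=\mathrm{sign}(h_i-\theta)$. Only $\poly(1/\delta)$ bits of $\theta$ matter. Since $\E_\theta H=h_i$ and $\dist(H,f)=(1-\ip Hf)/2$, inequality \eqref{eq:regret} gives
\[
\E\,\dist(H,f)\le\dist(c,f)+\eta .
\]
By Markov's inequality,
\[
\Prob\big[\dist(H,f)>\dist(c,f)+2\eta\big]\le\frac{\dist(c,f)+\eta}{\dist(c,f)+2\eta}\le1-\frac\eta2 .
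\]
Repeat the entire procedure $10/\eta$ times independently. With probability at least $1-e^{-5}$, one of the resulting hypotheses has error at most $\dist(c,f)+2\eta$. Using $C\eta^{-2}\log(1/\eta)$ fresh uniform queries, estimate all their errors to within $\eta$, with success probability at least $9/10$. Output the hypothesis with the smallest estimate. With probability at least $2/3$, its error is at most $\dist(c,f)+4\eta\le\dist(c,f)+\eps$.

The output is evaluated deterministically from a stored table in time $\poly(n)\Lambda^{O(m+R)}$, so it can be written as a circuit within a bound of the same form. All query points are chosen independently of the values of $f$. \qed

\section{DNF formulas and circuits of bounded depth}

The switching lemma makes a DNF of polynomial size trivial when a fraction of order $1/\log n$ of the coordinates is left free. Used directly, it would require $m$ of order $\log n$, and the running time would again be $n^{O(\log\log n)}$. The following lemma shows that we may leave free a fraction of order $\log\log n/\log n$.

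\begin{lem}\label{lem:shrink}
Fix $D\ge2$, $a\ge1$ and $0<\gamma<1$. There are constants $K$ and $L_0$, depending only on these, such that the following holds for all integers $L\ge L_0$. If $c$ is computed by a depth-$D$ circuit or by a decision list of size at most $2^L$, then
\[
\Delta_{m,R}(c)\le L^{-a}\qquad\text{for}\qquad m=\Big\lceil\frac{KL^{D-1}}{\log L}\Big\rceil,\quad R=\lfloor L^\gamma\rfloor .
\]
\end{lem}

\begin{proof}
Set
\[
\ell=2L,\qquad\beta=\frac{\gamma}{12a},\qquad\kappa=\frac{\gamma}{8\log(2/\beta)},\qquad k=\lfloor\kappa\log L\rfloor .
\]
Let $p_0=(10\ell)^{-(D-2)}$ and $p=1/(mp_0)$. Then
\begin{equation}\label{eq:load}
p\ell\le\frac{2\cdot20^{D-2}}K\log L ,
\end{equation}
and in particular $p\le1$ for large $L$. We generate the $(1/m)$-random restriction as a $p_0$-random restriction followed by a $p$-random one, and simplify $c$ in three steps. We use the fact that if $\dist(c,c')\le\alpha$, then $\E\,\dist(c_\rho,c'_\rho)\le\alpha$ for a random restriction $\rho$.

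\medskip\noindent\emph{Step 1: Reduction to a list of width $\ell$.}
If $c$ is a decision list, delete the rules with more than $\ell$ literals. This changes $c$ with probability at most $2^L2^{-\ell}=2^{-L}$, and every restriction of the new list has width at most $\ell$.

If $c$ is a circuit, define the height of a gate as the length of the longest path from it to an input. Replace each gate of height $1$ which reads more than $\ell$ distinct variables by its more likely value. This again changes $c$ with probability at most $2^{-L}$. All gates of height $1$ are now decision trees of depth at most $\ell$.

Apply $D-2$ successive $(1/10\ell)$-random restrictions. Suppose that before the $i$-th one, all gates of height at most $i$ are decision trees of depth at most $\ell$. A gate of height $i+1$ is an AND or an OR of such trees, hence a CNF or DNF of width at most $\ell$. By Lemma \ref{lem:switch}, the $i$-th restriction turns it into a decision tree of depth at most $\ell$, except with probability $2^{-\ell}$. Each gate is switched at most once, so the total failure probability is at most $2^{-L}$. If there is no failure, the output gate ends up as a CNF or DNF of width at most $\ell$.

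\medskip\noindent\emph{Step 2: Reduction to width $k$.}
Fix a list of width at most $\ell$, and apply the $p$-random restriction. Delete every rule that contains more than $k$ free variables. The restricted list then has width at most $k$.

The fixed values and a uniform assignment to the free variables together form a uniform point $x$, which is independent of the set of free variables. The deletions can change the value at $x$ only if the first rule satisfied by $x$ is deleted. Given $x$, this has probability at most
\[
\binom\ell{k+1}p^{k+1}\le\Big(\frac{ep\ell}{k+1}\Big)^{k+1}\le\Big(\frac{2e\cdot20^{D-2}}{K\kappa}\Big)^{\kappa\log L}\le L^{-a-1},
\]
by \eqref{eq:load} and $k+1\ge\kappa\log L$, provided that $K$ is large enough.

\medskip\noindent\emph{Step 3: Compression.}
By Lemma \ref{lem:compress}, a list of width at most $k$ is within distance $L^{-a}/4$ of such a list whose size is at most
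\[
t=(2/\beta)^{2k}(4L^a)^{3\beta}\le L^{\gamma/4}\cdot4L^{\gamma/4}.
\]
This list has a circuit with at most $t(k+1)+1\le L^\gamma$ gates when $L$ is large.

\medskip
Adding up the errors, $\Delta_{m,R}(c)\le2\cdot2^{-L}+L^{-a-1}+L^{-a}/4\le L^{-a}$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:depth} and \ref{thm:dnf}]
Increasing $L$ by a bounded amount, we may assume that it is a sufficiently large integer. We have $s\le2^L$, $\log n\le L$ and $\eps\ge L^{-A}$.

The first class is contained in the second, so let $c=\Phi(c_1,\ldots,c_q)$. Since $\Phi$ reads at most $2L^{1-\gamma}$ inputs, we may assume that $q\le2L^{1-\gamma}$. Apply Lemma \ref{lem:shrink} to each $c_i$, with $a=2A+D+1$ and with $\gamma/2$ in place of $\gamma$. The value of $m$ is the same for all $i$, and $m\le L^{D-1}$. Feeding the approximating circuits into $\Phi$ shows that for $R=\lceil3L^{1-\gamma/2}\rceil$,
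\[
\Delta_{m,R}(c)\le qL^{-a}\le2L^{-2A-D}\le2^{-10}\eps^2/m .
\]
Theorem \ref{thm:general} thus applies, with $\Lambda=L^{O(1)}$ and $m+R=O(L^{D-1}/\log L)$. The running time is
\[
\poly(n)\cdot L^{O(L^{D-1}/\log L)}=2^{O(L^{D-1})}.
\]
For $D=2$ this is $(ns)^{O_A(1)}\exp(O_A(\eps^{-1/A}))$, which proves Theorem \ref{thm:dnf}.
\end{proof}

\section{Proof of Theorem \ref{thm:formulas}}

We need shrinkage to hold with high probability. Estimates of this kind go back to \cite{IMZ19}, and we use their ideas of separating heavy variables and of cutting a formula into pieces. Our task is easier than theirs, because the restricted function may be computed by an arbitrary circuit. In this section $s$ is larger than a universal constant, and
\[
j=\lceil3\sqrt{\log s}\rceil,\qquad\text{so that}\qquad2^{-j^2}\le s^{-9}\quad\text{and}\quad2^{O(j)}=s^{o(1)}.
\]

\begin{lem}\label{lem:bp}
If $c$ has a branching program of size $s$, or a formula of size $s$ over the full binary basis, then $\Delta_{m,R}(c)\le s^{-4}$ for $m=\lceil\sqrt s\rceil$ and $R=\lceil2^{Cj}\sqrt s\rceil$.
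\end{lem}

\begin{proof}
Let $d_i$ be the number of nodes, or leaves, labelled by the variable $i$, so that $\sum_id_i\le s$. If all variables outside a set $U$ are fixed, then $c$ has a circuit with $O(1+\sum_{i\in U}d_i)$ gates.

Let $H=2^j\sqrt s$, and call $i$ heavy if $d_i>H$. There are at most $2^{-j}\sqrt s$ heavy variables. The probability that at least $j$ of them are free is therefore at most $(2^{-j}\sqrt s/m)^j\le2^{-j^2}$.

Let $X$ be the sum of $d_i$ over the free variables that are not heavy. Using $2^y\le1+y$ on $[0,1]$,
\[
\E\,2^{X/H}\le\prod_i\Big(1+\frac{d_i}{mH}\Big)\le e^{s/(mH)}\le2,
\]
so $\Prob[X\ge(j^2+1)H]\le2^{-j^2}$. Outside these two bad events, branching on the values of the free heavy variables gives a circuit for $c_\rho$ with $O(2^jj^2H)$ gates.
\end{proof}

\begin{lem}\label{lem:dm}
If $c$ has a De Morgan formula of size $s$, then $\Delta_{m,R}(c)\le s^{-4}$ for $m=\lceil s^{1/3}\rceil$ and $R=\lceil2^{Cj}s^{1/3}\rceil$.
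\end{lem}

\begin{proof}
Let $\ell=\lfloor m^2/(C_0^24^j)\rfloor$, with $C_0$ from Lemma \ref{lem:degree}. For large $s$ we have $8\le\ell\le s$.

We cut the formula into pieces, working from the leaves to the root. Whenever the current subtree at a node has at least $\ell/2$ leaves, or has two special leaves, remove it as a piece and put a new \emph{special leaf} in its place. What remains at the root is the last piece. Each piece has at most $\ell$ leaves, of which at most two are special.

A piece with at least $\ell/2$ leaves has at least $\ell/4$ ordinary leaves, so there are at most $4s/\ell$ such pieces. The pieces form a rooted tree, and every other piece is either the root or has two children in this tree. In a rooted tree, the nodes with two children are fewer than the nodes with none. Hence there are at most $8s/\ell+2$ pieces.

Substituting constants for the special leaves of a piece gives at most four functions of the original variables. Each is a constant or a De Morgan formula of size at most $\ell$. By Lemma \ref{lem:degree}, each has degree less than $j$ after the restriction, except with probability $(C_0\sqrt\ell/m)^j\le s^{-9}$. With probability at least $1-s^{-4}$, this holds for all of them.

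A Boolean function of degree less than $j$ has all its Fourier coefficients in $2^{-j}\mathbb Z$ \cite[Exercise 1.11]{OD14}. By Parseval's identity, at most $4^j$ of them are nonzero, and adding up the Fourier expansion gives a circuit with $2^{O(j)}$ gates. For each piece, use the values of its special leaves to select among its at most four circuits. This computes $c_\rho$ with $(8s/\ell+2)2^{O(j)}=2^{O(j)}s^{1/3}$ gates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formulas}]
In both lemmas, $s^{-4}\le2^{-10}\eps^2/m$ for $\eps\ge1/s$ and large $s$. By Theorem \ref{thm:general}, the running time is $\poly(n)(s\log n)^M$ for an integer $M=O(m+R)$. The inequality $y^M\le M!\,e^y$ with $y=\ln n$ gives $(\log n)^M\le n(2M)^M$. The time is therefore $\poly(n)\exp(O(M\log s))$, where $M=s^{1/3+o(1)}$ for De Morgan formulas and $M=s^{1/2+o(1)}$ in the other two cases.
\end{proof}

\appendix

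\section{Appendix: Postponed proofs}

\begin{proof}[Proof of Lemma \ref{lem:compress}]
The argument is that of \cite{LWZ21}. Let $\iota(x)$ be the index of the first term satisfied by $x$, if there is one, and let $p_i=\Prob[\iota=i]$. Let $\rho$ be a $(1-\beta)$-random restriction. Call $i$ \emph{attainable} under $\rho$ if $\iota(x)=i$ for some $x$ consistent with $\rho$, and let $q_i$ be the probability of this event.

We first show that $\sum_iq_i\le Q:=(2/\beta)^k$. Suppose that $i$ is attainable under $\rho$, as witnessed by $x$. Let $U$ be the set of free variables of $T_i$, and obtain $\rho'$ from $\rho$ by fixing them as in $x$. Then $\rho'$ fixes all the literals of $T_i$ to true. Any term with this property is satisfied by $x$, so $T_i$ is the first such term. Thus $\rho'$ determines $i$, and $(\rho',U)$ determines $(\rho,i)$. Also $\Prob[\rho]=\Prob[\rho']\,(2(1-\beta)/\beta)^{|U|}$. Summing over $\rho'$ and over the subsets $U$ of the corresponding term gives
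\[
\sum_iq_i\le\Big(1+\frac{2(1-\beta)}\beta\Big)^k\le Q .
\]

Next, let $\varphi$ be the indicator of $\{\iota=i\}$, and let $a(\rho)=\E[\varphi_\rho]$ be its mean on the subcube $\rho$. Then $\E a=p_i$, and $a$ vanishes unless $i$ is attainable. By the hypercontractive inequality \cite[Chapter 9]{OD14},
\[
\E a^2=\sum_S\beta^{|S|}\hat\varphi(S)^2\le p_i^{2/(1+\beta)}.
\]
Cauchy--Schwarz gives $p_i^2\le q_i\,\E a^2$. Hence $p_i^\alpha\le q_i$ for $\alpha=2\beta/(1+\beta)$, and so $\sum_ip_i^\alpha\le Q$.

Keep only the rules with $p_i\ge\theta:=(\delta/Q)^{1/(1-\alpha)}$. The value at $x$ can change only if rule $\iota(x)$ was removed, which has probability at most $\theta^{1-\alpha}\sum_ip_i^\alpha\le\delta$. The number of rules kept is at most
\[
Q\theta^{-\alpha}=Q(Q/\delta)^{\alpha/(1-\alpha)}\le Q^2\delta^{-3\beta},
\]
since $\alpha/(1-\alpha)=2\beta/(1-\beta)\le3\beta\le1$.
\end{proof}

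\begin{proof}[Proof of Lemma \ref{lem:degree}]
We use the following Fourier tail bound, which Tal \cite{Tal14} derived from Reichardt's theorem \cite{Rei11}. For a De Morgan formula $g$ of size at most $\ell$ and every $k\ge0$,
\[
\sum_{|S|\ge k}\hat g(S)^2\le C\exp\big(-k/(C\sqrt\ell)\big).
\]
Let $\mathcal S$ be a random set with law $\hat g(S)^2$. The tail bound gives $\E|\mathcal S|^k\le k!\,(C_1\sqrt\ell)^k$ for all $k\ge1$ and some constant $C_1\ge1$. If $F$ is the set of free coordinates, then
\[
\E\sum_{|S|=k}\widehat{g_\rho}(S)^2=\Prob\big[|\mathcal S\cap F|=k\big]\le p^k\,\E\binom{|\mathcal S|}k\le(C_1p\sqrt\ell)^k .
\]
If $g_\rho$ has degree exactly $k$, its coefficients lie in $2^{-k}\mathbb Z$, so its weight on level $k$ is at least $4^{-k}$. By Markov's inequality, $\Prob[\deg g_\rho=k]\le(4C_1p\sqrt\ell)^k$. Take $C_0=8C_1$. The lemma is trivial if $C_0p\sqrt\ell>1$, and otherwise it follows by summing over $k\ge j$.
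\end{proof}

\end{document}
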